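# Crossed braided tensor categories of twisted modules for arbitrary automorphism groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be a $\mathbb Z_{\ge0}$-graded $C_2$-cofinite vertex operator algebra and $G$ any group of automorphisms of $V$, for example $\operatorname{Aut}V$. We prove that products of twisted intertwining operators converge and are associative, and that the twisted modules form a $G$-crossed braided tensor category. If $V$ is simple and self-contragredient, this category is rigid and faithfully graded. If $V$ is strongly rational, it is also semisimple. These results were previously known for finite $G$.

## 1. Introduction

Throughout, $V=\bigoplus_{n\ge0}V_n$ is a $C_2$-cofinite vertex operator algebra. It is *strongly rational* if it is also simple, self-contragredient and rational, with $V_0=\mathbb C\mathbf 1$.

For $g\in\operatorname{Aut}V$, let $\mathcal C_g$ be the category of grading-restricted generalized $g$-twisted modules. Here $g$ need not have finite order or be semisimple [H3, B]. Put $\mathcal C_G=\bigoplus_{g\in G}\mathcal C_g$, and define $T_k:\mathcal C_g\to\mathcal C_{kgk^{-1}}$ by $Y_{T_kX}(v,x)=Y_X(k^{-1}v,x)$.

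### Previous results

*Trivial $G$.* The category $\mathcal C_1$ is braided monoidal [HLZ, H2]. Huang proved it rigid for strongly rational $V$ [H1]. McRae recently extended this to all simple self-contragredient $V$ [M2].

*Finite $G$.* Xu [X1] proved Huang's conjecture that $\mathcal C_G$ is a faithfully graded $G$-crossed braided fusion category when $V$ is strongly rational; see also [X2]. A second route to the crossed structure needs no rationality. It combines McRae's construction from $V^G$-modules [M1] with Riesen's theorem that $V^G$ is $C_2$-cofinite when $V$ is simple and $V_0=\mathbb C\mathbf 1$ [R]. For $g$ of finite order, nonvanishing and semisimplicity of $\mathcal C_g$ go back to [DLM] and [CM].

*Infinite $G$.* This case is an open problem of Huang [H4]; see the introduction of [DH]. Twisted modules are constructed by generators and relations in [H5]. Tensor product bifunctors are constructed under additional assumptions in [DH], and for abelian groups in [H6]. Tan [T] derives differential equations for abelian groups under Noetherian hypotheses, but obtains convergence only for finite ones. For conformal nets, crossed braided categories are known for arbitrary groups [Mü, MS].

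### New results

**Theorem A.** *Let $G\le\operatorname{Aut}V$ be any subgroup.*

1. *Each $\mathcal C_g$ is a finite abelian category and contains every finitely generated weak $g$-twisted module.*
2. *For $X\in\mathcal C_g$ and $W\in\mathcal C_h$ there is an object $X\boxtimes W\in\mathcal C_{gh}$ with a universal twisted intertwining operator $\mathcal Y=\mathcal Y_{X,W}$. The bifunctor $\boxtimes$ is right exact.*
3. *Matrix coefficients of products $\mathcal Y_1(a_1,z_1)\cdots\mathcal Y_n(a_n,z_n)b$ of twisted intertwining operators converge absolutely and locally uniformly for $|z_1|>\dots>|z_n|>0$. Those of iterates $\mathcal Y_1(\mathcal Y_2(a,z_1-z_2)b,z_2)c$ do so for $|z_2|>|z_1-z_2|>0$.*
4. *$\mathcal C_G$ is a $G$-crossed braided monoidal category with unit $V$ and action $T_k$. Its associator $\mathcal A$ and crossed braiding $\beta:X\boxtimes W\to T_gW\boxtimes X$ are characterized by*
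$$\mathcal A\,\mathcal Y(\mathcal Y(a,z_1-z_2)b,z_2)c=\mathcal Y(a,z_1)\mathcal Y(b,z_2)c\qquad(z_1>z_2>z_1-z_2>0),\tag{1.1}$$
$$\beta\,\mathcal Y(a,z)b=e^{zL(-1)}\mathcal Y(b,e^{\pi i}z)a.\tag{1.2}$$

The axioms of a crossed braiding are those of [EGNO, §8.24]. Module maps are extended to weight completions without change of notation.

**Theorem B.** *Suppose that $V$ is also simple and self-contragredient.*

1. *$\mathcal C_G$ is rigid, and duals of objects of $\mathcal C_g$ lie in $\mathcal C_{g^{-1}}$.*
2. *$\mathcal C_g\ne0$ for every $g\in\operatorname{Aut}V$.*
3. *If $V$ is strongly rational, then for every $g\in\operatorname{Aut}V$, every weak $g$-twisted module is a direct sum of simple objects of $\mathcal C_g$.*

For strongly rational $V$ and finite $G$, we recover the main theorem of [X1]. New cases include the affine algebras $L_k(\mathfrak g)$, $k\in\mathbb Z_{>0}$, with $G=\operatorname{Aut}\mathfrak g$, and the triplet algebras with $G=PSL_2(\mathbb C)$.

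### Method

For infinite $G$ there is no finite branched cover to work on, and $V^G$ need not be $C_2$-cofinite. The usual theory of regular singular points is also unavailable. For example, the $A_1$ lattice algebra has simple twisted modules whose weights include all $(\sigma+n)^2$, $n\in\mathbb Z$. For generic $\sigma$ these fill infinitely many classes modulo $\mathbb Z$.

We replace covers by flat bundles and glue their sections by a Neumann series; compare the use of Cauchy kernels in [GL]. This gives differential equations over a ring of Dirichlet series, from which both convergence and factorization follow. The construction of the tensor product inside a dual space follows ideas of [HLZ, GZ]. Recovering an intermediate module from expansion coefficients follows [HLZ, X1].

Theorem A uses only standard formal calculus and complex analysis. Theorem B uses two further results, stated in §6.

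## 2. Twisted modules

Fix $g$. Let $A=A_g$ be the grading-preserving operator on $V$ with $e^{2\pi iA}=g$ whose eigenvalues have real part in $[0,1)$.

A *weak $g$-twisted module* is a space $M$ with a linear map $Y(\cdot,x):V\to\operatorname{Hom}(M,M\{x\}[\log x])$ such that $Y(\mathbf 1,x)=1$, $Y(x^Av,x)m\in M((x))$, and, for $u,v\in V_{\le d}$ and $N\ge2d$,
$$\begin{gathered}(x_1-x_2)^N[Y(u,x_1),Y(v,x_2)]=0,\\ \big((x_1-x_2)^NY(u,x_1)Y(v,x_2)\big)\big|_{x_1=x_2+x_0}=x_0^N\,Y(Y(u,x_0)v,x_2).\end{gathered}\tag{2.1}$$
These are the equivariance and duality axioms of [H3, DH] in algebraic form; see [B].

The module lies in $\mathcal C_g$ if it is a direct sum of finite-dimensional generalized $L(0)$-eigenspaces $M_{[\mu]}$ with $\operatorname{Re}\mu$ bounded below. Write $\pi_\mu$ for the projections and $\overline M=\prod M_{[\mu]}$. The graded dual $M'$ lies in $\mathcal C_{g^{-1}}$, with $Y_{M'}(v,x)$ the transpose of $Y_M(e^{xL(1)}(-x^{-2})^{L(0)}v,x^{-1})$ [DH, §2].

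A *local current* is an element $f\in x^A(V\otimes\mathbb C((x)))$. It acts by $Y[f]=\operatorname{Res}_xY(f(x),x)$. The standard consequences of (2.1) are
$$[Y[f],Y[f']]=Y[[f,f']],\quad [f,f']:=\sum_{j\ge0}\tfrac1{j!}(\partial^jf)_{(j)}f',\qquad Y[(\partial+L(-1))f]=0,\tag{2.2}$$
and, on objects of $\mathcal C_g$,
$$Y[f]\,e^{\ell L(0)}=e^{\ell L(0)}\,Y[f^\ell],\qquad f^\ell(x):=e^{\ell(1-L(0))}f(e^\ell x).\tag{2.3}$$

Put $v\langle n\rangle=Y[x^{A+L(0)-1+n}v]$ for $n\in\mathbb Z$. If $v$ is homogeneous and is a generalized eigenvector of $A$ with eigenvalue $\alpha$, we call $v\langle n\rangle$ a *mode* of $v$. It shifts weights by $-n-\alpha$, and its *degree* is the real number $-n-\operatorname{Re}\alpha$. A weak module is *$\mathbb R$-graded* if it has a grading that each mode shifts by its degree.

Fix $d_0\ge2$ with $V_n\subset C_2(V)$ for $n>d_0$. The next lemma is a version of familiar spanning arguments; compare [Mi] and [T, §8].

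**Lemma 2.1.** *Let $M$ be a weak module generated by $m$.*

*(a) For each $k$, the images of the modes of degree $\ge k$ of vectors in $V_{\le d_0}$ span a subspace of finite codimension.*

*(b) If $M$ is $\mathbb R$-graded and $m$ is homogeneous, then for every $s$ the part of $M$ of degree $\le s$ is finite-dimensional.*

*Proof.* Let $F_pM$ be spanned by the products of modes of vectors of total weight $\le p$, applied to $m$. By (2.2), the modes induce commuting operators on $\operatorname{gr}M$. They generate a commutative algebra $B\cong\operatorname{gr}M$.

For homogeneous $v$, let $\bar v(x)$ be the series over $B$ induced by $Y(v,x)$. It lies in the ring of series $\sum b_{\gamma,j}x^\gamma(\log x)^j$ with finitely many terms in each half-plane $\operatorname{Re}\gamma\le s$.

By (2.1), the coefficients of $Y(Y(u,x_0)v,x)$ raise the filtration by at most $\operatorname{wt}u+\operatorname{wt}v$, and the induced series is $\bar u(x+x_0)\bar v(x)$. Hence $\overline{u_{(-1)}v}=\bar u\bar v$ and $\overline{u_{(-2)}v}=0$. So $v\mapsto\bar v(x)$ is an algebra homomorphism on $V/C_2(V)$.

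It follows that $\bar v=0$ when $\operatorname{wt}v>d_0$, and that each $\bar v(x)$ is a root of a nonzero complex polynomial $P$. Modulo any prime ideal of $B$, the series ring is a domain, so $\bar v(x)$ becomes a constant root of $P$. Thus $bP(b)$ is nilpotent for each coefficient $b$ of $\bar v(x)$.

Therefore $B$ is generated by the symbols of the modes of a basis of $V_{\le d_0}$, and each generator is algebraic over $\mathbb C$. For each $s$, only finitely many nonzero generators have degree $\le s$. Both claims follow. ∎

**Proof of Theorem A(1).** Let $M$ be a weak module and $m\in M$. Let a mode of degree $r$ act on $M\otimes\mathbb C[t^{\mathbb R}]$ as itself tensored with $t^r$. The relations (2.1) are homogeneous, so this is an $\mathbb R$-graded weak module. The degree-zero part of the submodule generated by $m\otimes1$ is finite-dimensional and $L(0)$-stable. So $L(0)$ is locally finite on $M$. Grading $M$ by real parts of weights, Lemma 2.1(b) shows that finitely generated modules lie in $\mathcal C_g$.

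For $\mathbb R$-graded modules with a common lower bound on degrees, the degreewise product is again a weak module. Let $H$ be the set of weights of minimal real part of nonzero cyclic modules. For each $\eta\in H$, choose such a module with a nonzero vector $m_\eta$ of weight $\eta$, and shift its grading to put $m_\eta$ in degree $0$. Apply Lemma 2.1(b) to the submodule of the product generated by $(m_\eta)_\eta$. It shows that one nonzero polynomial in $L(0)$ kills every $m_\eta$. So $H$ is finite.

The exact functor $M\mapsto\bigoplus_{\eta\in H}M_{[\eta]}$ kills no nonzero object of $\mathcal C_g$. Hence all objects have finite length, and their weights have real part at least $\min\operatorname{Re}H$. Take the degreewise product over all isomorphism classes of pairs $(M,m)$ with $m\in M_{[\eta]}$. The diagonal vector generates an object of $\mathcal C_g$ representing $M\mapsto M_{[\eta]}$. The sum of these objects over $\eta\in H$ is a projective generator. ∎

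In particular, Lemma 2.1 applies to the cyclic submodules generating any $M\in\mathcal C_g$, and likewise to $M'$. This gives the following statement.

**(C)** *The weight spaces of $M$ with real part $\le s$ have finite total dimension. Given $k$, each weight space of sufficiently large real part is spanned by images of modes of $V_{\le d_0}$ of degree $\ge k$. The same holds in $M'$, with transposes of modes of degree $\le-k$.*

## 3. Blocks and tensor products

### Currents and blocks

A *configuration* consists of real points $p_1>\dots>p_n$ with labels $g_1,\dots,g_n\in G$. Put $g=g_1\cdots g_n$. The points $p_i$ and $\infty$ are called *special*. Let $\Omega$ be the lower half-plane. Logarithms are principal unless indicated otherwise.

A *current* is a holomorphic map $f:\Omega\to V_{\le d}$, for some $d$, with two properties:

- it continues analytically along all paths in $\mathbb C\setminus\{p_i\}$;
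- $(w-p_i)^{-A_{g_i}}f$ extends meromorphically to $p_i$ for each $i$, and $w^{-A_g}f$ extends meromorphically to $\infty$.

Counterclockwise continuation around $p_i$ multiplies $f$ by $g_i$. Continuation around a large circle multiplies it by $g$.

For fixed $d$, take the flat bundle with this monodromy and extend it to $\mathbb P^1$ using the frames $(w-p_i)^{A_{g_i}+L(0)-1}$ and $w^{A_g+L(0)-1}$. Currents are its meromorphic sections with poles only at special points. Orders of zeros and poles refer to these frames.

By the Birkhoff–Grothendieck theorem, the bundle has a meromorphic frame that is holomorphic and invertible away from any one chosen special point. In such a frame, currents are vectors of rational functions. Interpolation, Euclidean division and the strong residue theorem for rational functions therefore give:

**(I)** Finite Laurent jets of a current can be prescribed at all special points but one.

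**(II)** Given $j$ and a special point, there is $m$ such that every local current at that point agrees, up to a pole of order $\le m$, with a current vanishing to order $j$ at the other special points.

**(III)** Suppose that at each special point we are given a formal expansion $F(v,w)$, linear in $v$, which turns local currents into Laurent series. These are the expansions of one function on $\Omega$, continuable along all paths, if and only if the residues of $F(f(w),w)\,dw$ sum to zero for every current $f$.

Let $X_i\in\mathcal C_{g_i}$ and $Z\in\mathcal C_g$. A current acts on $\bigotimes X_i$ by $\sum_iY[f_{p_i}]$, where $f_{p_i}$ is its expansion in $x=w-p_i$. It acts on $Z'\otimes\bigotimes X_i$ with the additional term $\xi\mapsto-\xi\circ Y[f_\infty]$ on $Z'$. A *block* is a functional on the latter space that kills every $f\cdot t$. Equivalently, it is a map
$$I:\textstyle\bigotimes X_i\to\overline Z\quad\text{with}\quad Y[f_\infty]I(t)=I(f\cdot t).$$
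If $I$ is a block at $(p_i)$ and $c$ is real, then $e^{cL(-1)}I$ is a block at $(p_i+c)$.

### Intertwining operators

Let $X\in\mathcal C_g$, $W\in\mathcal C_h$ and $Z\in\mathcal C_{gh}$. A *twisted intertwining operator* is a family $\mathcal Y(\cdot,z):X\otimes W\to\overline Z$, $z>0$, satisfying $\partial_z\mathcal Y(a,z)=\mathcal Y(L(-1)a,z)$ and duality. Duality means that
$$\langle\xi,Y(v,w)\mathcal Y(a,z)b\rangle,\qquad\langle\xi,\mathcal Y(Y(v,w-z)a,z)b\rangle,\qquad\langle\xi,\mathcal Y(a,z)Y(v,w)b\rangle$$
are the expansions at $\infty,z,0$ of one function on $\Omega$ that continues along all paths in $\mathbb C\setminus\{0,z\}$.

By (III), duality says that $\mathcal Y(\cdot,z)$ is a block at $(z,0)$. The current $w\omega$ and (2.3) then show that intertwining operators correspond bijectively to blocks $I$ at $(1,0)$, through
$$\mathcal Y(a,z)b=z^{L(0)}I(z^{-L(0)}a\otimes z^{-L(0)}b).\tag{3.1}$$
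This formula defines $\mathcal Y$ for every complex value of $\log z$. As in [HLZ], the degree in $\log z$ may depend on the power of $z$.

The definition in [DH] also bounds this degree and imposes a condition on several insertions of $V$. For strongly rational $V$ and finite $G$, both requirements are automatic [X1, §7]. So in that case our operators are exactly those of [X1].

We will use the notation
$$\mathcal Y_c(a,p;b,p')=e^{(p'-c)L(-1)}\mathcal Y(a,p-p')b,$$
and call $c$ the *centre*. For real $p>p'$ and real $c$, this is a block at $(p-c,p'-c)$.

### The tensor product

Fix a two-point configuration with labels $g,h$, and put $T=X\otimes W$. Let $\Gamma^s$ consist of the currents whose expansion at $\infty$ involves only modes of degree $\ge s$. Then $[\Gamma^s,\Gamma^{s'}]\subset\Gamma^{s+s'}$. Put
$$D_s=(T/\Gamma^sT)^*,\qquad D=\bigcup_sD_s\subset T^*.$$

**Proposition 3.1.** *$D$ is the graded dual of an object $X\boxtimes W\in\mathcal C_{gh}$. Evaluation $I:T\to D^*=\overline{X\boxtimes W}$ is a universal block, and the vectors $\pi_\mu I(t)$ span $X\boxtimes W$.*

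*Proof.* *Finiteness.* By (C), a homogeneous tensor of large real weight is a sum of terms in which a mode of degree $\ge k$ acts on one factor. By (II), this mode is the action of a current in $\Gamma^s$, up to modes of degree $\le m$. Here $m$ is independent of $k$. Taking $k\ge m+1$ and inducting on the real weight gives $\dim D_s<\infty$.

*Action.* By the bracket estimate, precomposition with any current preserves $D$, and $\Gamma^0$ preserves each $D_s$. By (I), each mode can be approximated at $\infty$ to any order by currents. So modes act on $D$ on the right, and they satisfy (2.2). The first identity of (2.1) follows, because the bracket of $V_{\le d}$-valued currents involves derivatives of order less than $2d$.

For $\lambda\in D$ and $t\in T$, (III) shows that $(\lambda Y(v,w))(t)$ and the series $\lambda(Y(v,w-p_i)t)$ are expansions of one function. In particular, $Y(\mathbf 1,w)=1$ on $D$.

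To prove the second identity of (2.1), choose a global frame $\Theta(w)$ and put $Y^\Theta(v,w)=Y(\Theta(w)v,w)$. Then $(\lambda Y^\Theta(v,w))(t)$ is rational, with a denominator $P(w)$ that depends on $t$ but not on $\lambda$. Consider
$$P(w_1)P(w_2)(w_1-w_2)^N\big(\lambda Y^\Theta(u,w_1)Y^\Theta(v,w_2)\big)(t).$$
Its powers of $w_1$ are bounded above, and it has no negative powers of $w_2$. By locality, the same holds with the variables exchanged. So it is a polynomial.

Remove $P$ and $\Theta$ from this polynomial. Expand the resulting function at $w_2=p_1$ and then at $w_1=p_1$, applying the one-variable statement coefficientwise. The result is
$$(w_1-w_2)^N\lambda\big(Y(u,w_1-p_1)Y(v,w_2-p_1)t\big).$$
By (2.1) for $X$, the Taylor coefficients of this function along $w_1=w_2$ are the one-variable functions attached to the vectors $u_{(j)}v$. Expanding at $\infty$ gives (2.1) on $D$.

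*Grading.* The operator $L(0)$ is the action of $w\omega\in\Gamma^0$. It preserves each $D_s$, so $D=\bigoplus D_{[\mu]}$. Start with a nonzero homogeneous vector of $D_s$ and repeatedly apply modes of degree $\ge1$ that do not kill it. This stays in $D_s$ and lowers the real weight, so it ends at a nonzero vector of $D_1$.

Hence the real weights of $D$ have a lower bound $\mu_0$. It follows that $D_{[\mu]}\subset D_s$ for $s>\operatorname{Re}\mu-\mu_0$, so $D_{[\mu]}$ is finite-dimensional. The graded dual of $D$, with the transposed action, therefore lies in $\mathcal C_{gh}$.

*Universality.* Evaluation is a block by construction. Any block $J:T\to\overline Z$ gives a map $Z'\to D$, $\xi\mapsto\xi\circ J$, commuting with modes. Its transpose is a module map $X\boxtimes W\to Z$ through which $J$ factors. The inclusion $D\subset T^*$ gives the spanning claim, and hence uniqueness. ∎

Using the configuration $(1,0)$, this proves Theorem A(2). Right exactness holds because blocks on a quotient are the blocks that vanish on the kernel. By uniqueness of universal objects, each translated block $\mathcal Y_c$ identifies $(X\boxtimes W)'$ with the space $D$ of its own configuration.

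### Action, braiding and unit

The current $kf$ acts on $T_kX\otimes T_kW$ as $f$ acts on $X\otimes W$. So $T_kX\boxtimes T_kW=T_k(X\boxtimes W)$, with the same operator $\mathcal Y$.

Let $I$ be a block at $(\frac12,-\frac12)$ with inputs $W_1\in\mathcal C_{g_1}$ and $W_2\in\mathcal C_{g_2}$. Put
$$I^\sharp(b\otimes a)=e^{\pi iL(0)}I(e^{-\pi iL(0)}a\otimes e^{-\pi iL(0)}b).$$
Given a current $f$ with labels $(g_2,g_2^{-1}g_1g_2)$, continue it to the upper half-plane through $(\frac12,\infty)$ and set $\tilde f=f^{\pi i}$. This continuation is $g_2$ times the continuation through $(-\frac12,\frac12)$. Hence
$$\tilde f_\infty=(f_\infty)^{\pi i},\qquad\tilde f_{-1/2}=(f_{1/2})^{\pi i},\qquad\tilde f_{1/2}=g_2(f_{-1/2})^{\pi i}.$$
The map $f\mapsto\tilde f$ is a bijection onto the currents with labels $(g_1,g_2)$. By (2.3), $I\mapsto I^\sharp$ is therefore a bijection onto the blocks with inputs $(W_2,T_{g_2^{-1}}W_1)$.

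Taking $(W_1,W_2)=(T_gW,X)$ gives the natural isomorphism $\beta$ of (1.2). Equivalently,
$$\beta\,\mathcal Y_c(a,p;b,p')=\mathcal Y_c(b,p';a,p)\qquad(p-p'\in\Omega).\tag{3.2}$$

By (2.1) and (III), $v\otimes b\mapsto Y(v,1)b$ is a block on $V\otimes X$. Conversely, let $I$ be any block on $V\otimes X$ at $(1,0)$. The currents $w^{A+n}v$ are holomorphic at $1$, so they kill $\mathbf 1$. Thus $I(\mathbf 1\otimes\cdot)$ commutes with all modes, including $L(0)$, and is a module map $X\to Z$. It determines $I$, since the current $w^Av/(w-1)$ sends $\mathbf 1$ to $v$.

We obtain isomorphisms $l:V\boxtimes X\to X$ and $r=l\beta_{V,X}^{-1}:X\boxtimes V\to X$, with
$$l\,\mathcal Y(v,z)b=Y(v,z)b,\qquad r\,\mathcal Y(a,z)\mathbf 1=e^{zL(-1)}a.\tag{3.3}$$

## 4. Sewing

### Setting

Take a planar rooted binary tree in which every non-root vertex has at least one leaf as a child. This includes the trees describing products, and all trees with at most four leaves.

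Label the edges by objects of the categories $\mathcal C_g$, so that the output sector at each vertex is the ordered product of its input sectors. Give each vertex $\nu$ a sphere with a two-point configuration. Let $T$ be the tensor product of the leaf modules and the graded dual of the root module.

An internal edge $e$ joins an input point $y$ of the parent sphere to the point $\infty$ of the child sphere. Call these the *input node* and *output node* of $e$. If $h$ is one of them, $h'$ denotes the other. The remaining special points are *marked*. Every sphere has a marked point.

The local coordinate $\zeta_h$ at a node is $w-y$ or $1/w$. Choose radii $r_h$ such that, on each sphere, the closed discs $|\zeta_h|\le r_h$ are disjoint and contain no marked point. Put
$$\mathcal U=\{\ell=(\ell_e):|e^{\ell_e}|<r_hr_{h'}\text{ for all }e\}.$$
For real $\ell\in\mathcal U$, the substitutions $w_{\rm parent}=y+e^{\ell_e}w_{\rm child}$ place all leaves on the root sphere. This is the *glued configuration*.

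Write a section near $h$ as $\sum_nc_{h,n}\zeta_h^n$ in the frame of §3. Let $A$ be the operator attached to the sector of $e$, and put
$$Q_{h,n}=e^{\ell_e(n+A)}\ \text{ at an input node},\qquad Q_{h,n}=e^{\ell_e(n-A)}\ \text{ at an output node}.$$

A current on the glued configuration is a tuple of sections, defined outside the discs $|\zeta_h|<e^{\ell_e}/r_{h'}$, with $f_{\rm child}=(f_{\rm parent})^{\ell_e}$ on the overlapping annuli. In coefficients this reads
$$c_{h',-n}=Q_{h,n}c_{h,n}.\tag{4.1}$$
We let such currents act on each leaf in the coordinate of that leaf's own sphere. By (2.3), this differs from the action in the root coordinate only by conjugation with powers of $e^{L(0)}$.

### A ring of Dirichlet series

For $\lambda=(\lambda_e)$ with complex entries, put $|\lambda|=\sum_e\operatorname{Re}\lambda_e$. Let $\mathcal F$ be the ring of formal sums
$$F=\sum_\lambda F_\lambda,\qquad F_\lambda\in\mathbb C[\ell]\,e^{\lambda\cdot\ell},$$
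having finitely many nonzero terms with $|\lambda|\le s$ for each $s$. The *order* of $F$ is the least $|\lambda|$ that occurs.

Fix a nonempty compact set $K\subset\mathcal U$. Write $\kappa+s$ for $(\kappa_e+s)_e$, and put $K^-=\{\kappa+s:\kappa\in K,\ s\le0\}$. Define
$$\|F\|=\sum_\lambda\ \sup_{\kappa\in K,\ s\le0}|F_\lambda(\kappa+s)|\,e^{-|\lambda|s/2}.$$
This norm is submultiplicative. Let $\mathcal R$ be the ring of series of finite norm that are a constant plus a series of positive order. Put
$$q=e^{\sum\ell_e},\qquad\mathcal S=\mathcal R[q^{-1}],\qquad\theta=\sum_e\partial_{\ell_e}.$$
Every finite sum lies in $\mathcal S$. Every element of $\mathcal S$ converges normally on bounded subsets of $K^-$.

**Lemma 4.1.** *Let $M\in\operatorname{Mat}_N(\mathcal R)$.*

*(a) Suppose there is one edge, or $K$ has an interior point. Then an element of $\mathcal S$ is determined by its sum on $K^-$.*

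*(b) Every solution $F\in\mathcal F^N$ of $\theta F=MF$ lies in $\mathcal S^N$.*

*(c) Suppose there is one edge and $K=\{\ell^0\}$ with $\ell^0$ real. Every solution of $dF/d\ell=MF$ on $(-\infty,\ell^0]$ is the sum of an element of $\mathcal S^N$. Moreover, if the sum of $F_1\in\mathcal S$ is the derivative of the sum of $F_0\in\mathcal S$, then $F_1=\theta F_0$.*

*Proof.* (a) Let $0\ne F\in\mathcal R$ have order $\sigma$. On a ray $\kappa+s$, the terms with $|\lambda|>\sigma$ sum to $o(e^{\sigma s})$ as $s\to-\infty$. Indeed, the norm controls those with $|\lambda|\ge2\sigma+2$, and the others are finite in number. For suitable $\kappa$, the terms with $|\lambda|=\sigma$ sum to $e^{\sigma s}$ times a nonzero finite combination of functions $s^je^{i\tau s}$, with $\tau$ real. Such a combination does not tend to zero. So the sum of $F$ is not identically zero.

(b) Multiplying $F$ by a power of $q$ adds a scalar to $M$. So we may assume that $F$ has positive order. Each term then has finite norm, and integrating along rays from $-\infty$ gives
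$$\|F_\lambda\|\le\frac2{|\lambda|}\,\|\theta F_\lambda\|.\tag{4.2}$$
Put $n(s)=\sum_{|\lambda|\le s}\|F_\lambda\|$ and fix $s_0>4\|M\|$. Since $M$ has nonnegative order, (4.2) gives $n(s)\le n(s_0)+\frac12n(s)$. So $n(s)$ is bounded.

(c) Write $M=M_0+M_+$, with $M_0$ constant and $M_+$ of positive order. The operator $\theta-M_0$ is surjective on each $\mathbb C[\ell]^Ne^{\lambda\ell}$. For each vector $v$ in a Jordan basis of $M_0$, start with $F^{(0)}=e^{\ell M_0}v$ and solve
$$(\theta-M_0)F^{(j+1)}=M_+F^{(j)}$$
term by term, introducing no new exponents. The sums $\sum_jF^{(j)}$ are $N$ formal solutions. They are independent because their leading terms are. By (a) and (b), they sum to a basis of solutions.

For the last claim, multiply $F_0$ by a power of $q$ and adjust $F_1$ accordingly, so that both have positive order. By (4.2), the termwise integral of $F_1$ from $-\infty$ lies in $\mathcal R$. It has the same sum as $F_0$, so (a) applies. ∎

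### Gluing currents

Fix $d$ and a basis of $V_{\le d}$, and use $\ell^1$-norms on coordinates. For a tuple $f=(f_\nu)$ of $V_{\le d}$-valued currents, put
$$\|f\|=\sum_h\sum_{n\ge1}\|c_{h,n}(f)\|\,r_h^n.$$
We use the same formula when the coefficients are series.

**Lemma 4.2.** *Let $0<\rho<1$ and $\varepsilon>0$. There are an integer $m$ and linear maps $P_{h,n}$, $n\ge1$, from $V_{\le d}$ to currents on the sphere of $h$, with the following properties.*

1. *At all nodes, the coefficients of $P_{h,n}v$ of index $\le0$ vanish, except that $c_{h,-n}=v$.*
2. *Its poles at marked points have order $\le m$.*
3. *$P_{h,n}=O(r_h^{-n})$, locally uniformly away from the marked points and the open disc $|\zeta_h|<r_h$.*
4. *$\|P_{h,n}v\|\le\varepsilon(\rho r_h)^{-n}\|v\|$.*

*Proof.* Choose a marked point $*$ on the sphere. Take a frame trivializing the bundle away from $*$, and a Möbius coordinate sending $*$ to infinity.

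In this frame, the principal part of the local section $\zeta_h^{-n}v$ is a rational function. Outside the disc it is given by a Cauchy integral over $|\zeta_h|=r_h$. It is therefore $O(r_h^{-n})$ outside a slightly larger disc, and its pole order at $*$ is bounded. By the maximum principle, its difference from $\zeta_h^{-n}v$ is $O(r_h^{-n})$ on that larger disc.

Remove the constant terms at the nodes using finitely many fixed currents from (I). This gives (1)–(3). Cauchy's estimates on slightly larger discs give $\|P_{h,n}\|=O(r_h^{-n})$, so (4) holds for all but finitely many $n$.

For each remaining $n$, use Runge's theorem to approximate the regular parts on the larger discs by a current that vanishes at the nodes and has a pole only at $*$. Subtracting it gives (4). These finitely many changes preserve (1)–(3), after increasing $m$. ∎

A *family* is a formal sum as in $\mathcal F$ whose coefficients are tuples of $V_{\le d}$-valued currents. It is *matched* if (4.1) holds for all $h$ and all $n\ge1$. It is *fully matched* if (4.1) also holds for $n=0$.

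**Proposition 4.3.** *To each family $f^0$ with finitely many terms, one can assign a matched family $f$ with the following properties. Put*
$$\delta_{h,n}=Q_{h,n}c_{h,n}(f^0)-c_{h',-n}(f^0)\qquad(n\ge1).$$

*(a) $c_{h,0}(f)=c_{h,0}(f^0)$. The order of $f-f^0$ is at least the least order of the $\delta_{h,n}$. The poles of $f-f^0$ at marked points have order $\le m$, with $m$ independent of $f^0$.*

*(b) $f\cdot t\in\mathcal S\otimes T$ for $t\in T$. If $f^0$ is independent of $\ell$ and has no poles at nodes, then $f\cdot t\in\mathcal R\otimes T$.*

*(c) Let $\ell^0\in K^-$ be real. If $f$ is fully matched, it sums at $\ell^0$ to a current on the glued configuration. Every $V_{\le d}$-valued current on that configuration arises in this way.*

*Proof.* Choose $\rho<1$ with $|e^{\kappa_e}|\le\rho r_hr_{h'}$ on $K$. For $n\ge1$, the eigenvalues of $n\pm A$ on $V_{\le d}$ have real parts at least $n-1$. These real parts are also bounded below by a positive constant. Hence $Q_{h,n}$ has entries in $\mathcal R$ of positive order, and
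$$\|Q_{h,n}\|\le C(\rho r_hr_{h'})^n$$
with $C$ independent of $n$.

Apply Lemma 4.2 with $\varepsilon=1/(2C)$, and define
$$Sf=\sum_h\sum_{n\ge1}P_{h',n}Q_{h,n}c_{h,n}(f).$$
Then $\|Sf\|\le\frac12\|f\|$, and $S$ raises orders by a fixed positive amount. Set
$$u=\sum_{h,n}P_{h',n}\delta_{h,n},\qquad f=f^0+\sum_{j\ge0}S^ju.$$
Since $f-f^0=u+S(f-f^0)$, we have
$$f-f^0=\sum_{h,n}P_{h',n}\big(Q_{h,n}c_{h,n}(f)-c_{h',-n}(f^0)\big).\tag{4.3}$$
So $f$ is matched and (a) holds. If $f^0$ has no poles at nodes, then $f=f^0+Sf$.

After multiplying by a power of $q$, we may assume that $f^0$ has coefficients in $\mathcal R$. Then $\|f\|<\infty$. By (4.3) and Lemma 4.2(3), each Laurent coefficient of $f$ at a marked point lies in $\mathcal R$. Only finitely many of these coefficients act nontrivially on a given $t$. This proves (b).

At $\ell^0$ we have $\sum_n\|c_{h,n}(f)\|r_h^n<\infty$ and $Q_{h,n}=O(e^{n\ell^0_e})$. So (4.3) converges outside the removed discs. If $f$ is fully matched, its sum satisfies (4.1) and is a glued current.

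Conversely, let $F$ be a glued current, and let $S_0$ be $S$ evaluated at $\ell^0$. By (4.1), $F-S_0F$ has no negative Laurent coefficients at the nodes. It is thus a tuple of currents without poles there.

Using (I), add to this tuple a finite family without poles at nodes that vanishes at $\ell^0$, choosing its constant terms as follows. At each input node $h$ the constant term is $0$, and at the corresponding output node it is $(e^{\ell_eA}-e^{\ell_e^0A})c_{h,0}(F)$. The resulting $f^0$ satisfies (4.1) for $n=0$, so $f$ is fully matched. Both $f(\ell^0)$ and $F$ solve $x=f^0(\ell^0)+S_0x$. Their difference therefore has $\|\cdot\|=0$, so it is killed by $S_0$ and vanishes. ∎

Let $\mathcal W\subset\mathcal S\otimes T$ be the $\mathcal R$-span of all $f\cdot t$, where $f$ is a fully matched family from Proposition 4.3, for any $d$.

**Lemma 4.4.** *There are $t_1,\dots,t_N\in T$ such that $T\subset\sum_j\mathcal Rt_j+\mathcal W$.*

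*Proof.* Take $d=d_0$. Given a mode at a marked point, use (II) to choose a current $f^0$ on that sphere which represents it up to a pole of bounded order and vanishes at the other special points. Take zero on the other spheres.

The resulting $f$ is fully matched. Up to sign, it acts as the given mode plus an $\mathcal R$-linear combination of operators that raise the real weight of $T$ by at most a fixed constant $m_1$. Apply (C) with $k=m_1+1$. Modulo $\mathcal W$, every homogeneous tensor of large real weight is then an $\mathcal R$-linear combination of tensors whose real weight is smaller by at least $1$. Induction finishes the proof. ∎

### Convergence

At each vertex $\nu$, choose a linear map $\phi_\nu$ from the tensor product of its inputs to its completed output. Compose these maps, inserting $e^{\ell_eL(0)}\pi_{\mu_e}$ on each internal edge, and sum formally over the weights $\mu_e$. This gives the *sewn series* $\Phi:T\to\mathcal F$, which we extend $\mathcal F$-linearly.

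For a matched family $f$ as above, we have
$$\sum_\nu\Phi^\nu(t)=\Phi(f\cdot t)+\sum_e\Phi^e(t).\tag{4.4}$$
Here $\Phi^\nu$ is obtained by viewing $\phi_\nu$ as a functional and precomposing it with the action of $f_\nu$. The series $\Phi^e$ is obtained by replacing $e^{\ell_eL(0)}$ with
$$c_{h,0}\langle0\rangle\,e^{\ell_eL(0)}-e^{\ell_eL(0)}\,c_{h',0}\langle0\rangle,$$
where $h$ is the input node of $e$.

To prove (4.4), note that the marked points contribute $\Phi(f\cdot t)$ to the left side. The two nodes of $e$ contribute the insertions
$$c_{h,n}\langle n\rangle\,e^{\ell_eL(0)}-e^{\ell_eL(0)}\,c_{h',-n}\langle n\rangle\qquad(n\in\mathbb Z).$$
By (2.3), such an insertion vanishes whenever (4.1) holds for $n$. Only finitely many terms occur below any given order, so all rearrangements are legitimate. If $f$ is fully matched, every $\Phi^e$ is zero.

**Theorem 4.5.** *If all $\phi_\nu$ are blocks, then $\Phi(t)\in\mathcal S$ for every $t$ and every $K$. In particular, $\Phi(t)$ converges normally on compact subsets of $\mathcal U$. For real $\ell\in\mathcal U$, its sum is a block on the glued configuration.*

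*Proof.* The left side of (4.4) vanishes, so $\Phi(\mathcal W)=0$.

By (I), choose a constant $f^0$ without poles at nodes, with constant term $\omega$ at every input node and $0$ at every output node. Since $\omega\langle0\rangle=L(0)$, equation (4.4) gives
$$\theta\Phi(t)=-\Phi(f\cdot t),\qquad f\cdot t\in\mathcal R\otimes T.$$
By Lemma 4.4, the vector $(\Phi(t_j))_j$ solves an equation $\theta F=MF$ over $\mathcal R$. Lemmas 4.1(b) and 4.4 now give $\Phi(t)\in\mathcal S$ for all $t$. The last claim follows by evaluating $\Phi(\mathcal W)=0$ at $\ell$ and using Proposition 4.3(c). ∎

By (3.1), a composite of intertwining operators with variables $z_\nu$ is a sewn series with $\ell_e=\log z_{\rm child}-\log z_{\rm parent}$, up to operators $z_\nu^{\pm L(0)}$ on the external vectors. For products and for the iterate, any radii $r_h<1$ are allowed. This proves Theorem A(3).

## 5. Associativity and coherence

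Fix $X_i\in\mathcal C_{g_i}$ for $i=1,2,3$, and $Z\in\mathcal C_{g_1g_2g_3}$. A *correlator* is a $C^1$ family of blocks $\Psi(p)$, defined for all real $p_1>p_2>p_3$, such that $\partial_{p_i}$ acts as $L(-1)$ on $X_i$.

The currents $\omega$ and $w\omega$ give finite-dimensional linear differential equations along translations and dilations. So a correlator is determined by its values on any set of configurations meeting every orbit of these transformations.

Using universal operators, define
$$\mathsf L=\sum_\mu\mathcal Y_0\big(\pi_\mu\mathcal Y_c(a_1,p_1;a_2,p_2),c;\,a_3,p_3\big),\qquad c=\tfrac12(p_1+p_2),$$
$$\mathsf R=\sum_\mu\mathcal Y_0\big(a_1,p_1;\,\pi_\mu\mathcal Y_c(a_2,p_2;a_3,p_3),c\big),\qquad c=\tfrac12(p_2+p_3).$$
We call these *midpoint series*. Their child configuration is $(\frac12,-\frac12)$, so the output radius can be any number below $2$. By Theorem 4.5, a midpoint series converges whenever the third point lies outside the closed disc whose diameter joins the inner pair. This includes all real ordered configurations.

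**Lemma 5.1.** *$\mathsf L$ and $\mathsf R$ are correlators. At $p=(z_1,z_2,0)$ with $z_1>z_2>z_1-z_2>0$, they equal the iterate and the product in (1.1), respectively.*

*Proof.* We treat $\mathsf L$; the proof for $\mathsf R$ is the same. It is a block by Theorem 4.5.

Differentiate termwise in $p_i$. We obtain the insertion of $L(-1)$ on $a_i$, plus terms from the motion of $c$. The latter are a constant multiple of $B_\mu-B_{\mu-1}$, where $B_\mu$ is the $\mu$-th term with $L(-1)\pi_\mu$ in place of $\pi_\mu$. After a shift of index, $\sum B_\mu$ is the series $\mathsf L$ with $a_1\otimes a_2$ replaced by $L(-1)a_1\otimes a_2+a_1\otimes L(-1)a_2$. It converges absolutely, so the extra terms cancel.

Next, let $z=p_1-p_2$ be small compared with $p_2-p_3$, and put
$$G_\mu(c)=\langle\xi,\mathcal Y_0(\pi_\mu\mathcal Y(a_1,z)a_2,c;a_3,p_3)\rangle.$$
The series $\sum G_\mu$ converges normally on $|c-p_2|\le\frac12(p_2-p_3)$. Expand each $G_\mu(p_2)$ in its Taylor series about $p_2+z/2$. By Cauchy's estimates, the double series converges absolutely. Regrouping it by total weight gives $\langle\xi,\mathsf L\rangle$. So $\mathsf L$ equals the iterate for small $z$, and then on the stated region by analyticity. ∎

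**Theorem 5.2.** *The maps $F\mapsto F\mathsf L$ and $F\mapsto F\mathsf R$ are bijections from $\operatorname{Hom}((X_1\boxtimes X_2)\boxtimes X_3,Z)$ and $\operatorname{Hom}(X_1\boxtimes(X_2\boxtimes X_3),Z)$, respectively, onto the space of correlators.*

*Proof.* Use the one-edge tree of the given bracketing, with both configurations equal to $(\frac12,-\frac12)$. Write $T=T_{\rm out}\otimes T_{\rm in}$, where $T_{\rm in}=X\otimes W$ is the inner pair. Let $I$ be the universal block on $T_{\rm in}$.

The glued configurations with $\ell<\log2$ meet every orbit. Restrict a correlator to them, in the normalization of §4. This gives blocks $\Psi(\ell)$ satisfying
$$\tfrac d{d\ell}\Psi(t)=\Psi(Et),$$
where $E$ is the action of $w\omega$ on $T_{\rm in}$. By Proposition 3.1, it suffices to show that $\Psi$ is sewn from $I$ and a unique block $J$ on the root sphere.

Uniqueness follows from Lemma 4.1(a), because the vectors $\pi_\mu I(t)$ span $X\boxtimes W$. It therefore suffices to construct $J$ on each ray $\ell\le\ell^0$, where $\ell^0<\log2$. Choose the radii so that $\ell^0\in\mathcal U$, and take $K=\{\ell^0\}$.

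*Step 1: expansion.* By Proposition 4.3(c), $\Psi$ kills $\mathcal W$. By Lemma 4.4, the vector $(\Psi(t_j))_j$ solves a differential equation over $\mathcal R$. Lemmas 4.1 and 4.4 then show that every $\Psi(t)$ is the sum of a unique series $\sum_\lambda\Psi_\lambda(t)\in\mathcal S$. Its order is at least $-c_0$, with $c_0$ independent of $t$. The identities $\Psi(\mathcal W)=0$ and $\theta\Psi=\Psi\circ E$ hold as identities of series.

*Step 2: the inner block.* Let $f^0$ be zero on the root and a current in $\Gamma^s$, $s\ge1$, on the child. The resulting $f$ is fully matched, and $f-f^0$ has order $\ge s-1$. Hence
$$\Psi(f^0\cdot t)=-\Psi((f-f^0)\cdot t)$$
has order $\ge s-1-c_0$.

So for $o\in T_{\rm out}$ and $s>\operatorname{Re}\lambda+c_0+1$, the functional $\Psi_\lambda(o\otimes\cdot)$ belongs to $D_s[\ell]e^{\lambda\ell}$. On the finite-dimensional space $D_s$, the operator $E$ acts as $L(0)$. The differential equation therefore gives
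$$\Psi_\lambda(o\otimes\cdot)=\psi_{\lambda,o}\,e^{\ell L(0)},\qquad\psi_{\lambda,o}\in D_{[\lambda]}.$$
Define $J(o\otimes x)=\langle\psi_{\lambda,o},x\rangle$ for $x\in(X\boxtimes W)_{[\lambda]}$. Then $\Psi$ is the series sewn from $J$ and $I$.

*Step 3: $J$ is a block.* Let $F$ be a current on the root sphere, with a pole of order at most $n_0\ge0$ at the node $h$. Fix $N>0$. By (I), there is a finite family $F'$ on the child, of order $\ge-n_0$, with
$$c_{h',-n}(F')=Q_{h,n}c_{h,n}(F)\quad(-N-n_0\le n\le N),\qquad c_{h',-n}(F')=0\quad(n>N).$$
For $f^0=(F,F')$, every mismatch $\delta$ in Proposition 4.3 has order $\ge N$. So $f$ is fully matched, and $f_{\rm root}-F$ has order $\ge N$.

Apply (4.4). Its right side vanishes. So does the child's term on the left, because $I$ is a block. Hence the series sewn from $J\circ f_{\rm root}$ and $I$ is zero.

It follows that the series sewn from $J\circ F$ and $I$ has order at least $N+\mu_0$, where $\mu_0$ is a lower bound for the real weights of $X\boxtimes W$. Since $N$ is arbitrary, this series is zero. Since the vectors $\pi_\mu I(t)$ span, $J\circ F=0$. ∎

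By Yoneda's lemma, there is a unique isomorphism $\mathcal A$ with $\mathcal A\mathsf L=\mathsf R$. Uniqueness makes it natural, and Lemma 5.1 gives (1.1). We now check the remaining axioms in Theorem A(4).

**Triangle.** Put $b=\mathbf 1$ in (1.1) and use (3.3). By Taylor's theorem,
$$\mathcal Y(e^{(z_1-z_2)L(-1)}a,z_2)c=\mathcal Y(a,z_1)c.$$
So $(1\boxtimes l)\mathcal A(r^{-1}\boxtimes1)$ fixes the universal operator, and is the identity.

**Pentagon.** Consider the five composites of three universal operators, with each subtree centred at its last leaf. As in [X1], work near $p=(7,6,4,0)$.

Around the subtrees with leaves $12$, $23$, $34$, $123$ and $234$, draw circles with centres $6,4,0,4,0$ and radii slightly larger than $1,2,4,3,6$. In each of the five trees, the two relevant circles are disjoint and enclose exactly their own leaves. Thickening them to thin annuli gives radii as in §4. So all five double series converge absolutely near $p$.

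Each arrow of the pentagon sends its source series to its target series:

- For an associator with a tensor product as one argument, fix the weight in that argument and apply (1.1).
- For $\mathcal A\boxtimes1$ or $1\boxtimes\mathcal A$, fix the weight in the triple product and apply that component of (1.1).

In both cases, absolute convergence permits summation over the fixed weight. The pairs $(z_1,z_2)$ that occur are near $(3,2)$, $(7,4)$, $(6,4)$ and $(7,6)$, all of which lie in the range of (1.1).

So the difference of the two routes kills the source series on a real open set. By analyticity it does so on $\mathcal U$. By Lemma 4.1(a), it kills every term. These terms span the source by Proposition 3.1, so the pentagon commutes.

**Hexagons.** For a bracketed word such as $2(13)$, let $\mathsf F_{2(13)}$ be the corresponding midpoint series. The vector $a_i$ always sits at $p_i$, and the modules carry the twists $T_g$ required by the hexagon.

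First take $p=(\zeta,1,0)$ with $\zeta\in\Omega$. According as the inner pair is $\{1,2\}$, $\{1,3\}$ or $\{2,3\}$, the series converges on
$$\operatorname{Re}\zeta>0,\qquad\operatorname{Re}\zeta<1,\qquad|\zeta-\tfrac12|>\tfrac12.$$
Consider the two chains
$$\mathsf F_{(12)3}\xmapsto{\beta\boxtimes1}\mathsf F_{(21)3}\xmapsto{\ \mathcal A\ }\mathsf F_{2(13)}\xmapsto{1\boxtimes\beta}\mathsf F_{2(31)},$$
$$\mathsf F_{(12)3}\xmapsto{\ \mathcal A\ }\mathsf F_{1(23)}\xmapsto{\ \beta\ }\mathsf F_{(23)1}\xmapsto{\ \mathcal A\ }\mathsf F_{2(31)}.$$

The braiding steps hold term by term, by (3.2). The three associator steps hold on the real intervals $(0,1)$, $(1,\infty)$ and $(-\infty,0)$, respectively. On each interval the relevant differences are positive, so both series are holomorphic across it.

The pairwise intersections of the three domains inside $\Omega$ are connected. Each borders the corresponding interval and contains $\frac12-i$. Hence all six steps hold near $\zeta=\frac12-i$.

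The two composite morphisms therefore agree on $\mathsf F_{(12)3}$ near that point. By continuation, they agree on it for real $\zeta>1$. By Theorem 5.2, they are equal. This is the first crossed hexagon.

For the second, take $p=(1,0,\zeta)$ with $\operatorname{Im}\zeta>0$, and use
$$\mathsf F_{1(23)}\xmapsto{1\boxtimes\beta}\mathsf F_{1(32)}\xmapsto{\mathcal A^{-1}}\mathsf F_{(13)2}\xmapsto{\beta\boxtimes1}\mathsf F_{(31)2},$$
$$\mathsf F_{1(23)}\xmapsto{\mathcal A^{-1}}\mathsf F_{(12)3}\xmapsto{\ \beta\ }\mathsf F_{3(12)}\xmapsto{\mathcal A^{-1}}\mathsf F_{(31)2}.$$
The same three inequalities describe the domains, and the same argument applies at $\zeta=\frac12+i$.

**Equivariance.** The functor $T_k$ changes neither the underlying spaces nor the universal operators. So it preserves $\mathcal A$ and $\beta$, which are characterized by (1.1) and (1.2). Its unit constraint is $k^{-1}:V\to T_kV$. This is compatible with (3.3) and with $T_kT_{k'}=T_{kk'}$.

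This completes the proof of Theorem A. ∎

## 6. Rigidity, nonvanishing and semisimplicity

On $\mathcal C_1$, the universal property, (1.1) and (3.3) characterize the monoidal structure of [HLZ]. We use two known results.

- If $V$ is simple, $\mathbb Z_{\ge0}$-graded, self-contragredient and $C_2$-cofinite, then $\mathcal C_1$ is rigid [M2, Theorem 4.5]. For strongly rational $V$, [H1] suffices throughout this section.
- If $\sigma$ is the flip of $V\otimes V$, then the category of weak $\sigma$-twisted $V\otimes V$-modules is equivalent to the category of weak $V$-modules [BDM]. In particular, it is nonzero.

**Lemma 6.1.** *If $0\ne X\in\mathcal C_g$, then $X'\boxtimes X\ne0$ and $X\boxtimes X'\ne0$.*

*Proof.* Since $X''\cong X$, it suffices to prove the first claim. Place $X'$ at $1$ and $X$ at $0$. Put $B=e^{\pi iL(0)}e^{-L(1)}$, and define the nonzero functional
$$\lambda(\xi\otimes b)=\langle B\xi,e^{L(1)}b\rangle.$$
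For $w\in\Omega$, put $x=w/(1-w)$ and $\tilde v=e^{(1-w)L(1)}(1-w)^{-2L(0)}v$. Consider
$$F(v,w)=\langle B\xi,\,Y(\tilde v,x)\,e^{L(1)}b\rangle.$$
This is a finite sum of terms $x^\gamma(\log x)^j(1-w)^n$.

The $L(1)$-conjugation formula [FHL, §5.2] follows from the Virasoro commutators, so it holds for twisted modules. It reads $e^{L(1)}Y(v,w)e^{-L(1)}=Y(\tilde v,x)$. Thus the expansion of $F$ at $0$ is $\lambda(\xi\otimes Y(v,w)b)$.

The transpose of $Y(\tilde v,x)$ is
$$Y_{X'}\big(e^{wL(1)}(-w^{-2})^{L(0)}v,\,x^{-1}\big),\qquad x^{-1}=e^{\pi i}(w-1)/w.$$
By the conjugation formulas for $L(1)$ and $L(0)$, this equals $BY_{X'}(v,w-1)B^{-1}$. So the expansion of $F$ at $1$ is $\lambda(Y(v,w-1)\xi\otimes b)$.

Let $v\in V_n$. As $w\to\infty$ we have $x\to-1$ and $\tilde v=O(w^{-n})$, because $L(1)^{n+1}v=0$. The $V_n$-component of a current $f\in\Gamma^1$ is $O(w^{n-2})$, since the label at $\infty$ is trivial. So $F(f(w),w)\,dw$ has no residue at $\infty$. The residue theorem gives $\lambda\in D_1$, and hence $D\ne0$. ∎

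The next argument shows that rigidity of the neutral component is enough. Semisimple results of this kind appear in [De, DM].

**Proof of Theorem B(1).** Let $0\ne P\in\mathcal C_1$. Since $P$ has duals, the functor $-\boxtimes P$ is exact on $\mathcal C_G$. The evaluation $P\boxtimes P^\vee\to V$ is nonzero, so it is surjective because $V$ is simple. By right exactness, every $N$ is a quotient of $N\boxtimes P\boxtimes P^\vee$. Thus $-\boxtimes P$ is faithful. Taking $P=W\boxtimes W'$ and using Lemma 6.1, we obtain:
$$-\boxtimes W\ \text{is faithful for every nonzero homogeneous }W.\tag{6.1}$$

Fix $X\in\mathcal C_g$. On each sector, $X\boxtimes-$ is a right exact functor between finite abelian categories. So it has a right adjoint $R$. The counit induces natural maps
$$\delta_{M,W}:R(M)\boxtimes W\to R(M\boxtimes W).$$
If $W$ has duals, $\delta_{M,W}$ is invertible. Indeed, both sides then represent the functor $N\mapsto\operatorname{Hom}(X\boxtimes N\boxtimes W^\vee,M)$, for the appropriate dual $W^\vee$.

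For any nonzero homogeneous $W$, we have, up to associators,
$$\delta_{M\boxtimes W,\,W'}\circ(\delta_{M,W}\boxtimes1_{W'})=\delta_{M,\,W\boxtimes W'}.\tag{6.2}$$
The right side is invertible, because $W\boxtimes W'\in\mathcal C_1$. So $\delta_{M,W}\boxtimes1$ is monic. Faithful functors reflect monomorphisms and epimorphisms, so (6.1) shows that $\delta_{M,W}$ is monic.

This holds for all $M$ and $W$. In particular, $\delta_{M\boxtimes W,W'}$ is monic. It is also epic by (6.2), and hence invertible. Thus $\delta_{M,W}\boxtimes1$ is invertible, and so is $\delta_{M,W}$ by (6.1).

Taking $M=V$, the counit $X\boxtimes R(V)\to V$ induces bijections
$$\operatorname{Hom}(N,R(V)\boxtimes W)\cong\operatorname{Hom}(X\boxtimes N,W)$$
for all $N$ and $W$. This says that $R(V)\in\mathcal C_{g^{-1}}$ is a dual of $X$. The argument with the tensor product reversed gives the other dual. ∎

**Proof of Theorem B(2).** The algebra $V\otimes V$ satisfies the same hypotheses as $V$. Apply the preceding results to it and its full automorphism group.

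Let $\Sigma$ be the set of automorphisms of $V\otimes V$ whose twisted sector is nonzero. It is closed under conjugation, by the functors $T_k$, and under products, by (6.1). It contains $\sigma$, by [BDM] and Theorem A(1). So for every $g\in\operatorname{Aut}V$ it contains
$$\big((g\otimes1)\,\sigma\,(g\otimes1)^{-1}\big)\,\sigma=g\otimes g^{-1}.$$
Restricting a nonzero $(g\otimes g^{-1})$-twisted module to $V\otimes\mathbf 1$ gives a nonzero weak $g$-twisted $V$-module. Its cyclic submodules lie in $\mathcal C_g$ by Theorem A(1). ∎

**Proof of Theorem B(3).** The unit $V$ is projective in $\mathcal C_G$, because $\mathcal C_1$ is semisimple. By rigidity, $\operatorname{Hom}(X,-)\cong\operatorname{Hom}(V,X^\vee\boxtimes-)$ is exact for every $X$. So $\mathcal C_g$ is semisimple. By Theorem A(1), every weak module is a sum of submodules lying in $\mathcal C_g$. It is therefore a direct sum of simple objects. ∎

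**Corollary 6.2.** *Let $V$ be strongly rational and holomorphic. Every automorphism $g$ has exactly one simple $g$-twisted module up to isomorphism. The associator defines a class in $H^3(\operatorname{Aut}V,\mathbb C^\times)$, with $\operatorname{Aut}V$ regarded as a discrete group, which restricts to the associator class of every finite subgroup.*

*Proof.* Here $\mathcal C_1$ is the category of finite-dimensional vector spaces. For simple $X\in\mathcal C_g$, duality and $\operatorname{End}X=\mathbb C$ show that $X$ is invertible. So $X\boxtimes-$ is an equivalence $\mathcal C_1\to\mathcal C_g$. The associators of the simple objects are then scalars, and the pentagon is the cocycle condition. ∎

## References

[B] B. Bakalov, Twisted logarithmic modules of vertex algebras, *Comm. Math. Phys.* 345 (2016).

[BDM] K. Barron, C. Dong, G. Mason, Twisted sectors for tensor product vertex operator algebras associated to permutation groups, *Comm. Math. Phys.* 227 (2002).

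[CM] S. Carnahan, M. Miyamoto, Regularity of fixed-point vertex operator subalgebras, arXiv:1603.05645.

[De] T. Deshpande, Heisenberg idempotents on unipotent groups, arXiv:0907.3344.

[DH] J. Du, Y.-Z. Huang, Twisted intertwining operators and tensor products of (generalized) twisted modules, *SIGMA* (2026), 086; arXiv:2501.15003.

[DLM] C. Dong, H. Li, G. Mason, Modular-invariance of trace functions in orbifold theory and generalized Moonshine, *Comm. Math. Phys.* 214 (2000).

[DM] T. Deshpande, S. Mukhopadhyay, Crossed modular categories and the Verlinde formula for twisted conformal blocks, *Camb. J. Math.* 11 (2023).

[EGNO] P. Etingof, S. Gelaki, D. Nikshych, V. Ostrik, *Tensor Categories*, AMS, 2015.

[FHL] I. Frenkel, Y.-Z. Huang, J. Lepowsky, On axiomatic approaches to vertex operator algebras and modules, *Mem. Amer. Math. Soc.* 104 (1993).

[GL] P. Gavrylenko, O. Lisovyy, Fredholm determinant and Nekrasov sum representations of isomonodromic tau functions, *Comm. Math. Phys.* 363 (2018).

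[GZ] B. Gui, H. Zhang, Analytic conformal blocks of $C_2$-cofinite vertex operator algebras I, arXiv:2305.10180.

[H1] Y.-Z. Huang, Rigidity and modularity of vertex tensor categories, *Commun. Contemp. Math.* 10 (2008).

[H2] Y.-Z. Huang, Cofiniteness conditions, projective covers and the logarithmic tensor product theory, *J. Pure Appl. Algebra* 213 (2009).

[H3] Y.-Z. Huang, Generalized twisted modules associated to general automorphisms of a vertex operator algebra, *Comm. Math. Phys.* 298 (2010).

[H4] Y.-Z. Huang, Some open problems in mathematical two-dimensional conformal field theory, *Contemp. Math.* 695 (2017).

[H5] Y.-Z. Huang, Generators, spanning sets and existence of twisted modules for a grading-restricted vertex (super)algebra, *Selecta Math.* 26 (2020).

[H6] Y.-Z. Huang, Cofiniteness and $P(z)$-tensor product bifunctors in orbifold theories associated to abelian but not-necessarily-finite groups, arXiv:2601.12834.

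[HLZ] Y.-Z. Huang, J. Lepowsky, L. Zhang, Logarithmic tensor category theory I–VIII, arXiv:1012.4193 and sequels.

[M1] R. McRae, Twisted modules and $G$-equivariantization in logarithmic conformal field theory, *Comm. Math. Phys.* 383 (2021).

[M2] R. McRae, Rigidity for pivotal braided r-categories of moderate growth and applications to vertex operator algebras, arXiv:2611.17732.

[Mi] M. Miyamoto, Modular invariance of vertex operator algebras satisfying $C_2$-cofiniteness, *Duke Math. J.* 122 (2004).

[MS] A. Marín-Salvador, Twisted representations of conformal nets and crossed balanced tensor categories, arXiv:2606.03623.

[Mü] M. Müger, Conformal orbifold theories and braided crossed $G$-categories, *Comm. Math. Phys.* 260 (2005).

[R] A. Riesen, Associated varieties of finite-group orbifolds, arXiv:2611.03611.

[T] D. Tan, Differential equations for twisted intertwining operators in abelian orbifold conformal field theory, arXiv:2611.16391.

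[X1] S. Xu, $G$-crossed braided tensor categories of twisted modules, arXiv:2610.29130.

[X2] S. Xu, Crossed modularity of twisted VOA modules, arXiv:2610.34193.
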